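\documentclass[12pt,a4paper,leqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\h}{\mathbf{h}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{On the distribution of Kloosterman fractions of binary forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ and $G$ be coprime binary forms of any positive degrees. We prove that the inverse of $F(u,v)$ modulo $G(u,v)$ is equidistributed, with a power saving, both over all pairs $(u,v)$ and over the pairs for which $u^2+v^2$ is prime. More generally, we determine exactly when finitely many fractions $P\overline{F}/G$ are jointly equidistributed. This extends theorems of Dinaburg and Sinai (1990) and of Duke, Friedlander and Iwaniec (1995), which concern $\overline{u}/v$. In high degree the variables are far too short for completion of sums. We sum instead along lines of smooth determinant, on which the modulus can be exchanged for a power of the determinant, and apply the $q$-van der Corput method. A pigeonhole argument removes the large non-smooth moduli that appear in the sums over primes.
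\end{abstract}

\maketitle

\section{Introduction}
For coprime positive integers $a$ and $b$, the least solution $x\geq 0$ of $ax-by=1$ is the inverse $\overline{a}$ of $a$ modulo $b$. It is a classical problem to decide whether the Kloosterman fractions $\overline{a}/b$ are equidistributed modulo one as $(a,b)$ runs through a given set. We consider the sets parametrized by two binary forms, $a=F(u,v)$ and $b=G(u,v)$. These can be arbitrarily sparse: for forms of degree $n$, the points with $|u|,|v|\leq T^{1/n}$ give only about $T^{2/n}$ of the roughly $T^2$ pairs of size $T$.

The case of all pairs goes back to Dinaburg and Sinai \cite{DS}; see also \cite{RR}. Dense product sets can be treated by the bilinear estimates of Duke, Friedlander and Iwaniec \cite{DFI2} and of Bettin and Chandee \cite{BC}. If $p=u^2+v^2$, then $\overline{u}/v$ is within $O(1/|uv|)$ of $\nu/p$ for a root of $\nu^2\equiv -1 \ (p)$. Thus the equidistribution of $\overline{u}/v$ over Gaussian primes is a case of the theorem of Duke, Friedlander and Iwaniec \cite{DFI1} on quadratic congruences to prime moduli. That theorem was extended by T\'oth \cite{Toth} and by Grimmelt and Merikoski \cite{GM}.

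If $F$ or $G$ is linear, the sum over all $(u,v)$ is accessible by reciprocity and Weil's bound. Otherwise neither variable exceeds the square root of the modulus. The first such case, $\overline{u^2}/v^2$, arises in Hooley's problem on the Pell equation \cite{Hooley}, where Fouvry \cite{Fouvry} treats it under a hypothesis on short Kloosterman sums. The unconditional substitutes of Bourgain \cite{Bourgain} and Xi \cite{Xi} rely on factorizations of the variables. We refer to \cite[Section 1.1]{SS} for a recent survey of such sums. We do not know of an earlier result for general forms, and we settle the problem in all degrees.

\begin{theorem}\label{main}
Let $F,G\in\Z[u,v]$ be non-constant forms which are coprime over $\Q$. Let $\mathcal{S}(X)$ be the set of $(u,v)\in\Z^2$ with $u^2+v^2\leq X^2$ at which the values of $F$ and $G$ are non-zero and coprime. There is a $\delta>0$, depending only on the degrees, such that for all intervals $I\subseteq\R/\Z$
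\[
\#\bigg\{(u,v)\in\mathcal{S}(X): \frac{\overline{F(u,v)}}{G(u,v)}\in I\bigg\}=|I|\,\#\mathcal{S}(X)+O_{F,G}(X^{2-\delta}).
\]
The same holds if $\mathcal{S}(X)$ is restricted to the pairs for which $u^2+v^2$ is prime.
\end{theorem}

Different fractions need not be independent, as the relation $\overline{u}/v+\overline{v}/u\equiv 1/(uv)$ shows. We can describe all relations of this kind. Write $[x,y]=x_1y_2-x_2y_1$. Let $F,G$ be as above, of degrees $f,g$, and let $P\neq0$ be an integral form with
\[
k:=f+g-1-\deg P\geq 1 .
\]
Every form of degree $f+g-1$ is uniquely $AF+BG$ with rational forms $A,B$ of degrees $g-1$ and $f-1$. Hence there are unique rational polynomials $A(x,y)$ and $B(x,y)$, of bidegrees $(g-1,k)$ and $(f-1,k)$, such that
\begin{equation}\label{bezout}
P(x)[x,y]^k=A(x,y)F(x)+B(x,y)G(x).
\end{equation}
Putting $x=y$ we see that $G(y)$ divides $A(y,y)$. We call
\[
C(y):=A(y,y)/G(y)
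\]
the \emph{residue form} of the triple $(F,G,P)$. It is a form of degree $k-1$, and it vanishes only if $P$ lies in the ideal $(F,G)$ of $\Q[u,v]$ (Lemma \ref{nonzero}).

Now fix triples $(F_\nu,G_\nu,P_\nu)$ for $1\leq\nu\leq r$, with the associated $f_\nu,g_\nu,k_\nu,A_\nu,B_\nu,C_\nu$, and put $d:=\max_\nu(f_\nu+g_\nu)$. Fix also $z_0\in\Z^2$ and an integer $q\geq1$. Let $\ZZ$ be the set of $z\equiv z_0\ (q)$ such that $F_\nu(z)$ and $G_\nu(z)$ are non-zero and coprime for every $\nu$. For $z\in\ZZ$ define
\[
\xi(z):=\bigg(\frac{P_\nu(z)\overline{F_\nu(z)}}{G_\nu(z)}\bigg)_{\nu\leq r}\in(\R/\Z)^r .
\]

\begin{theorem}\label{joint}
Let $\mathcal{S}$ be either $\ZZ$ or the set of $z\in\ZZ$ for which $|z|^2$ is prime.

\emph{(i)} Suppose that $C_1,\dots,C_r$ are linearly independent over $\Q$. There is a $\delta=\delta(d)>0$ such that for every convex set $\Omega\subseteq\{|z|\leq X\}$ and every box $I\subseteq(\R/\Z)^r$
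\[
\#\{z\in\mathcal{S}\cap\Omega:\xi(z)\in I\}=|I|\,\#(\mathcal{S}\cap\Omega)+O(X^{2-\delta}).
\]

\emph{(ii)} Suppose that they are linearly dependent. There is a non-zero $\h\in\Z^r$ such that $\|\h\cdot\xi(z)\|\ll1/|z|$ for all but $O(X^{2-1/d})$ of the $z\in\ZZ$ with $|z|\leq X$.
\end{theorem}

Theorem \ref{main} is the case $r=1$, $P_1=1$.

\begin{remark}
The residue form of $\overline{u^a}/v^b$ is $(-1)^{b-1}\binom{a+b-2}{a-1}y_1^{b-1}y_2^{a-1}$. Therefore any finitely many of the fractions $\overline{u^a}/v^b$ with $a,b\geq1$ are jointly equidistributed, also over the Gaussian primes.
\end{remark}

\begin{remark}
For $p\equiv1\ (4)$ let $\alpha_p=c_0+c_1p+c_2p^2+\cdots$, with $0\leq c_j<p$, be the $p$-adic unit root of Frobenius on the curve $y^2=x^3-x$. Write $p=u^2+v^2$ with $u+iv\equiv1\ (2+2i)$, and $(u+iv)^j=R_j+iI_j$. Then $\alpha_p\equiv u+vR_j\overline{I_j}\ (p^j)$. For $j\geq2$ the triple $(I_j,(u^2+v^2)^j,vR_j)$ has $k=2j-2$. Its residue form is non-zero, because $j+1<2j$ and $I_j\nmid vR_j$. Hence $(c_1/p,\dots,c_r/p)$ is equidistributed for every $r$, although $\|c_0/p\|\leq 2p^{-1/2}$.
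\end{remark}

\begin{remark}
The exponent $\delta$ is effective, but the proof gives a value that is exponentially small in a power of $d$. The homogeneity of $F$ and $G$ is essential to the argument, and we prove nothing for general polynomials in two variables.
\end{remark}

\subsection{Structure of the proof}
In Section \ref{hbsection} we reduce Theorem \ref{joint}(i) to a Type I and a Type II estimate for the Weyl sums. Section \ref{expsection} contains the bounds for exponential sums, Section \ref{recsection} contains the algebra, and the two estimates are proved together in Section \ref{typesection}.

The identity \eqref{bezout} shows that on a line $z+sm$, $s\in\Z$, our fraction is essentially a rational function of $s$ to the fixed modulus $[z,m]^k$. This modulus is much larger than the length of the line, but the direction $m$ is at our disposal. We show that every primitive $z$ has the expected number of short directions $m$ for which $[z,m]$ is a product of small primes. On these lines the $q$-van der Corput method \cite{GR,HB2} gives cancellation. Thus no factorization is required of $u$, $v$, $F(z)$ or $G(z)$.

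The exchange of a varying modulus for a resultant, which is then made to factorize, is used by Heath-Brown \cite{HB2} with lines in one fixed direction. The $q$-van der Corput method is applied to squares of smooth numbers by Xi \cite{Xi} and Merikoski \cite{Merikoski}. As in the latter paper, we take the primes from disjoint dyadic intervals and bound the complete sums to prime power moduli through their critical points \cite{CZ}.

In the sums over primes $z$ is replaced by $wz$ for a Gaussian integer $w$. The modulus then gains the factor $|w|^{2k}$, which is large and need not be smooth. However, the poles of this part of the phase depend only on $z/m$ modulo the conjugate of $w$, and there are more lines than such classes. For the lines in one class the unwanted phases lie in a group of polynomial size. After H\"older's inequality they cancel by the pigeonhole principle (Lemma \ref{group}). The combination of short shifts with H\"older's inequality is that of Burgess \cite{Burgess}. The cancellation is a higher-moment form of the device of sorting a variable into residue classes before Cauchy--Schwarz, as in \cite{Zhang,Polymath} and, for roots of congruences, in the work of Lee \cite[Lemma 3.2]{Lee}.

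\subsection{Notations}
We identify $(u,v)\in\Z^2$ with $z=u+iv$, so that $[wz,wm]=|w|^2[z,m]$. We call $z$ primitive if $(u,v)=1$. The complex conjugate of a Gaussian integer $w$ is written $w^*$. The distance from $t$ to the nearest integer is $\|t\|$, and $\E$ denotes the average over a finite set.

Put $e(t)=e^{2\pi it}$. Let $\psi_p$ be the character of $\Q_p/\Z_p$ with $\psi_p(a/p^n)=e(a/p^n)$ for $a\in\Z$. Then $e(t)=\prod_p\psi_p(t)$ for $t\in\Q$.

Implied constants may depend on the fixed forms, on $q$, and on an arbitrarily small $\epsilon>0$. The letter $\eta$ stands for a positive number depending only on $d$, not always the same one. We fix a positive integer $R$ which is divisible by $q$ and by the resultant of each pair $F_\nu,G_\nu$, and for which all $RA_\nu$, $RB_\nu$, $RC_\nu$ have integer coefficients.

\section{Applying Heath-Brown's identity}\label{hbsection}
Assume that $C_1,\dots,C_r$ are linearly independent. For non-zero $\h\in\Z^r$ let
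\[
\Phi(z):=e(\h\cdot\xi(z))\quad\text{if } z\in\ZZ,\qquad \Phi(z):=0\quad\text{otherwise}.
\]
This function is supported on primitive $z$. Put
\[
\B_U:=\{u+iv:\ U\leq u<2U,\ -u\leq v<u\}.
\]
Every non-zero Gaussian integer lies in exactly one of the convex sets $i^a\B_U$ with $0\leq a\leq3$ and $U=1,2,4,\dots$. We call these sets tiles.

\begin{prop}[Type I estimate]\label{typei}
Let $0<|\h|\leq U^{1/2}$ and $w\in\Z[i]$ with $0<|w|^2\ll U^3$. Then for every convex $\Omega\subseteq\B_U$
\[
\sum_{z\in\Omega}\Phi(wz)\ll U^{2-\eta}.
\]
\end{prop}

\begin{prop}[Type II estimate]\label{typeii}
Let $0<|\h|\leq U^{1/2}$ and $w_1,w_2\in\Z[i]$ with $|w_1|\neq|w_2|$ and $0<|w_1w_2|^2\ll U^3$. Then for every convex $\Omega\subseteq\B_U$
\[
\sum_{z\in\Omega}\Phi(w_1z)\overline{\Phi(w_2z)}\ll U^{2-\eta}.
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{joint}(i)]
By the Erd\H{o}s--Tur\'an--Koksma inequality it suffices to show that
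\[
\sum_{z\in\mathcal{S}\cap\Omega}\Phi(z)\ll X^{2-\eta}\qquad\text{for } 0<|\h|\leq X^{1/20}.
\]
The tiles of size less than $X^{1/2}$ contribute $O(X)$, so we may assume that $\Omega\subseteq i^a\B_Y$ with $X^{1/2}\leq Y\leq X$. If $\mathcal{S}=\ZZ$, we apply Proposition \ref{typei} with $w=i^a$.

Consider the primes. The intersection of $\Omega$ with a disc is convex, and prime powers and inert primes contribute $O(Y^{1+\epsilon})$. By partial summation it is therefore enough to bound $\sum_{z\in\Omega}\Lambda(z)\Phi(z)$, where $\Lambda$ is the von Mangoldt function on the ideals of $\Z[i]$. Let $\mu_0$ be the M\"obius function of $\Z[i]$ restricted to norms at most $2Y^{2/3}$. On ideals of norm at most $8Y^2$, Heath-Brown's identity \cite{HB1} reads
\[
\Lambda=\sum_{j=1}^3(-1)^{j-1}\binom3j\,\mu_0^{*j}*1^{*(j-1)}*\log \mathrm{N} .
\]
We pass from ideals to generators and restrict each variable to a tile. This leaves $O(\log^6Y)$ sums
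\[
\sum_{z_1\cdots z_{2j}\in\Omega}c_1(z_1)\cdots c_{2j}(z_{2j})\Phi(z_1\cdots z_{2j}),
\]
where $z_t$ lies in a tile of size $U_t$ and $\prod_tU_t\asymp Y$. Here $c_t(z)$ equals $1$ or $\log|z|^2$, unless $c_t=\mu_0$ and $U_t\ll Y^{1/3}$.

Suppose that some $U_t\geq Y^{2/5}$. We fix the other variables, whose product $w$ satisfies $|w|^2\ll Y^{6/5}\leq U_t^3$, and move a unit from $z_t$ to $w$. Proposition \ref{typei} and partial summation give the bound $Y^{2-\eta}$.

Otherwise some subproduct $Y_1$ of the $U_t$ lies in $[Y^{1/5},Y^{2/5}]$. Then we have $O(1)$ sums of the shape
\[
\Sigma=\sum_{|w|\asymp Y_1}\ \sum_{\substack{z\in\B_U\\ wz\in\Omega}}a_wb_z\Phi(wz),\qquad U\asymp Y/Y_1,\quad a_w,b_z\ll Y^\epsilon .
\]
By Cauchy--Schwarz,
\[
|\Sigma|^2\ll Y^{\epsilon}U^2\sum_{|w_1|,|w_2|\asymp Y_1}\bigg|\sum_{z\in\B_U\cap w_1^{-1}\Omega\cap w_2^{-1}\Omega}\Phi(w_1z)\overline{\Phi(w_2z)}\bigg| .
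\]
There are $O(Y_1^{2+\epsilon})$ pairs with $|w_1|=|w_2|$. Proposition \ref{typeii} applies to the others, because $Y_1^4\leq Y^{8/5}\ll U^3$. Thus $|\Sigma|^2\ll Y^{4+\epsilon}(Y_1^{-2}+U^{-\eta})$, which is sufficient.
\end{proof}

\section{Incomplete exponential sums}\label{expsection}
\subsection{Complete sums}
For a function $\phi$ on $\Z/q_0\Z$ and $n\geq1$, the Gowers norm \cite{Gowers} is given by
\[
\|\phi\|_{U^n}^{2^n}=\E_{s,x_1,\dots,x_n}\prod_{\omega\in\{0,1\}^n}\mathcal{C}^{|\omega|}\phi(s+\omega\cdot x),
\]
where $\mathcal{C}$ is complex conjugation. We need Weil's bound in the following form (cf. \cite[Section 4]{Polymath}): if $a_1,\dots,a_t\in\mathbb{F}_p$ are distinct and $b_1,\dots,b_t\in\mathbb{F}_p^\times$, then
\begin{equation}\label{weil}
\sum_{s\in\mathbb{F}_p\setminus\{-a_1,\dots,-a_t\}}e\bigg(\frac1p\sum_{j=1}^tb_j\overline{(s+a_j)}\bigg)\ll_tp^{1/2}.
\end{equation}

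\begin{lemma}\label{complete}
Let $p$ be a prime, $k\geq1$, and $c,\gamma\in\Z$ with $p\nmid\gamma$. Let $\rho$ be a quotient of two polynomials in $\Z_p[s]$ whose denominator takes unit values at all $s\not\equiv-c\ (p)$. Suppose that the reduction of $\rho$ modulo $p$ is the rational function $\gamma/(s+c)$. Define
\[
\phi(s):=\psi_p(\rho(s)/p^k)\quad\text{if } p\nmid s+c,\qquad\phi(s):=0\quad\text{otherwise}.
\]
Then $\phi$ has period $p^k$ and $\|\phi\|_{U^n}^{2^n}\ll_np^{-1/2}$.
\end{lemma}

\begin{proof}
The periodicity is clear. For all but a proportion $O_n(1/p)$ of the $x$, the $2^n$ numbers $\omega\cdot x$ are distinct modulo $p$. Fix such an $x$ and consider the average over $s$. If $k=1$ it is $O_n(p^{-1/2})$ by \eqref{weil}. If $k\geq2$, then
\[
\rho(s+p^{k-1}t)\equiv\rho(s)-p^{k-1}t\gamma(s+c)^{-2}\pmod{p^k}.
\]
Averaging over $t$ modulo $p$ leaves only those $s$ for which
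\[
\sum_\omega(-1)^{|\omega|}(s+c+\omega\cdot x)^{-2}\equiv0\pmod p.
\]
The poles are distinct, so this rational function is non-zero and has $O_n(1)$ zeros. Hence the average is $O_n(1/p)$.
\end{proof}

\subsection{The $q$-van der Corput method}
\begin{lemma}\label{vdc}
Let $n\geq1$ and let $q_0,\dots,q_n\leq Q$ be pairwise coprime. Let $\phi_t$ have period $q_t$ and satisfy $|\phi_t|\leq1$. Then for any positive integer $V$
\[
\bigg|\E_{1\leq s\leq V}\prod_{t=0}^n\phi_t(s)\bigg|\leq\|\phi_0\|_{U^n}+O(nQ^2/V).
\]
\end{lemma}

\begin{proof}
With an error $O(nQ^2/V)$ we may replace $s$ by $s+q_1x_1+\dots+q_nx_n$ and average over $0\leq x_t<q_0$. Fix $s$. For $t\geq1$ the factor $\phi_t$ does not depend on $x_t$. We apply Cauchy--Schwarz $n$ times, the $t$-th application duplicating $x_t$ and removing $\phi_t$. This bounds the $2^n$-th power of the absolute value of the average over $x$ by
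\[
\E_{x^{(0)},x^{(1)}}\prod_{\omega\in\{0,1\}^n}\mathcal{C}^{|\omega|}\phi_0\big(s+q_1x_1^{(\omega_1)}+\dots+q_nx_n^{(\omega_n)}\big).
\]
Each $q_tx_t$ is uniformly distributed modulo $q_0$, so this equals $\|\phi_0\|_{U^n}^{2^n}$.
\end{proof}

\subsection{Removing a group of twists}
In the next lemma nothing is assumed about the twists $\chi_j$ except that they lie in a group which is not too large.

\begin{lemma}\label{group}
Let $\Gamma$ be a finite multiplicative group of functions of modulus one on a finite set. Let $\chi_1,\dots,\chi_J\in\Gamma$, and let $\theta,\phi_1,\dots,\phi_J$ be functions on the same set which are bounded by one. Let $\ell\geq1$, and suppose that
\[
\big|\E_s\,\phi_{j_1}(s)\cdots\phi_{j_\ell}(s)\overline{\phi_{j_{\ell+1}}(s)\cdots\phi_{j_{2\ell}}(s)}\big|\leq\Delta
\]
whenever some index occurs exactly once among $j_1,\dots,j_{2\ell}$. Then
\[
\Big(\E_{j\leq J}\big|\E_s\,\theta(s)\chi_j(s)\phi_j(s)\big|\Big)^\ell\ll_\ell\Delta^{1/2}+\big(|\Gamma|J^{-\ell}\big)^{1/2}.
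\]
\end{lemma}

\begin{proof}
For suitable $|c_j|=1$, the average on the left is at most $\E_s|\E_jc_j\chi_j(s)\phi_j(s)|$. For $\mathbf{j}=(j_1,\dots,j_\ell)$ write $\chi_{\mathbf{j}}=\chi_{j_1}\cdots\chi_{j_\ell}$, and define $c_{\mathbf{j}}$ and $\phi_{\mathbf{j}}$ likewise. By H\"older's inequality the $\ell$-th power is at most
\[
\E_s\big|\E_{\mathbf{j}}\,c_{\mathbf{j}}\chi_{\mathbf{j}}(s)\phi_{\mathbf{j}}(s)\big|\leq\sum_{\chi\in\Gamma}\E_s\big|\E_{\mathbf{j}}\,1_{\chi_{\mathbf{j}}=\chi}\,c_{\mathbf{j}}\phi_{\mathbf{j}}(s)\big| .
\]
Let $\alpha_\chi$ be the proportion of $\mathbf{j}$ with $\chi_{\mathbf{j}}=\chi$. Let $\beta_\chi$ be the proportion of pairs $(\mathbf{j},\mathbf{j}')$ which have $\chi_{\mathbf{j}}=\chi_{\mathbf{j}'}=\chi$ and in which no index occurs exactly once. By Cauchy--Schwarz the term for $\chi$ is at most $(\Delta\alpha_\chi^2+\beta_\chi)^{1/2}$. We have $\sum_\chi\alpha_\chi=1$. Also $\sum_\chi\beta_\chi\ll_\ell J^{-\ell}$, since the pairs counted involve at most $\ell$ different indices. The lemma follows from $\sum_\chi\beta_\chi^{1/2}\leq(|\Gamma|\sum_\chi\beta_\chi)^{1/2}$.
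\end{proof}

\section{Reciprocity}\label{recsection}
\subsection{The residue form}
\begin{lemma}\label{nonzero}
If the residue form of $(F,G,P)$ vanishes, then $P\in(F,G)$.
\end{lemma}

\begin{proof}
If $C=0$, then $A(y,y)=B(y,y)=0$. For each rational $y\neq0$ the linear form $[x,y]$ therefore divides $A(x,y)$ and $B(x,y)$, and \eqref{bezout} gives $P(x)[x,y]^{k-1}\in(F,G)$. These powers span the forms of degree $k-1$, so $P$ times any such form lies in $(F,G)$.

By descending induction on the degree, it remains to show the following: if $Q$ is a form of degree at most $f+g-3$ with $x_1Q,x_2Q\in(F,G)$, then $Q\in(F,G)$. Write $x_jQ=a_jF+b_jG$ with forms $a_j,b_j$. Then
\[
(x_2a_1-x_1a_2)F+(x_2b_1-x_1b_2)G=0 .
\]
This relation has degree less than $f+g$, so both brackets vanish. Hence $x_1$ divides $a_1$ and $b_1$, and $Q\in(F,G)$.
\end{proof}

Call $x$ \emph{regular} if $F_\nu(x)\neq0$ and $|G_\nu(x)|\geq|x|^{g_\nu-1}$ for every $\nu$. For regular $x$ and any $y\in\R^2$ we have
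\begin{equation}\label{size}
A_\nu(x,y)/G_\nu(x)\ll|y|^{k_\nu}.
\end{equation}

\begin{lemma}\label{regular}
Uniformly for non-zero $w\in\Z[i]$, there are $O(X^{2-1/d})$ Gaussian integers $|z|\leq X$ for which $wz$ is not regular.
\end{lemma}

\begin{proof}
The zeros of $F_\nu(wz)$ account for $O(X)$ points. Let $\beta$ be the angle between $x$ and the nearest real line on which $G_\nu$ vanishes, with $\beta=1$ if there is none. Factorizing $G_\nu$ gives $|G_\nu(x)|\gg(\beta|x|)^{g_\nu}$. So each remaining $z$ makes an angle $O(|z|^{-1/d})$ with one of $O(1)$ lines.
\end{proof}

\begin{proof}[Proof of Theorem \ref{joint}(ii)]
The left side of \eqref{bezout} is unchanged by $y\mapsto y+tx$. Differentiating at $t=0$, we see that $G(x)$ divides $\partial_tA(x,y+tx)|_{t=0}$. This polynomial has degree $g$ in $x$, so the quotient depends on $y$ alone. Taking $x=y$ identifies the quotient as $kC(y)$. Thus
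\begin{equation}\label{derivative}
\partial_tA(x,y+tx)=kG(x)C(y+tx).
\end{equation}

Forms of different degrees are independent, so there is a non-trivial integer relation $\sum a_\nu C_\nu=0$ in which all the $k_\nu$ that occur are equal. Let $z\in\ZZ$ be regular and choose $y\in\Z^2$ with $[z,y]=1$. By \eqref{bezout},
\[
R\sum_\nu a_\nu\frac{P_\nu(z)\overline{F_\nu(z)}}{G_\nu(z)}\equiv R\sum_\nu a_\nu\frac{A_\nu(z,y)}{G_\nu(z)}\pmod 1 .
\]
By \eqref{derivative} the right side does not change when $y$ is replaced by $y+tz$ with real $t$. We may therefore take $y$ orthogonal to $z$, so that $|y|=1/|z|$. Now \eqref{size} and Lemma \ref{regular} give the claim with $h_\nu=Ra_\nu$.
\end{proof}

\subsection{Local factors}
Let $x,y\in\Z[i]$ with $[x,y]\neq0$. For a prime $p$ put $\Phi_p:=\prod_\nu\Phi_{\nu,p}$, where
\[
\Phi_{\nu,p}(x,y):=\begin{cases}
\psi_p\Big(-\dfrac{h_\nu A_\nu(x,y)}{[x,y]^{k_\nu}G_\nu(x)}\Big)&\text{if } p\nmid G_\nu(x),\\[10pt]
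\psi_p\Big(\dfrac{h_\nu B_\nu(x,y)}{[x,y]^{k_\nu}F_\nu(x)}\Big)&\text{if } p\mid G_\nu(x),\ p\nmid F_\nu(x),\\[10pt]
0&\text{if } p\mid G_\nu(x),\ p\mid F_\nu(x).
\end{cases}
\]
In the last case $p$ divides $R$ or $x$. Hence $\Phi_p(x,y)=1$ whenever $p\nmid R[x,y]$.

\begin{lemma}\label{local}
If $x$ is regular and $[x,y]\neq0$, then
\[
\Phi(x)=1_{x\equiv z_0\,(q)}\ e\bigg(\sum_\nu\frac{h_\nu A_\nu(x,y)}{[x,y]^{k_\nu}G_\nu(x)}\bigg)\prod_p\Phi_p(x,y).
\]
\end{lemma}

\begin{proof}
Both sides vanish unless $x\in\ZZ$. In that case we treat each $\nu$ separately and drop it from the notation. By \eqref{bezout} we have $hP/(FG)=a+b$, where $a=hA/([x,y]^kG)$ and $b=hB/([x,y]^kF)$. Therefore
\[
e\bigg(\frac{hP\overline{F}}{G}\bigg)=\prod_{p\mid G}\psi_p(a+b)=e(a)\prod_{p\nmid G}\psi_p(-a)\prod_{p\mid G}\psi_p(b).\qedhere
\]
\end{proof}

\section{Type I and Type II estimates}\label{typesection}
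We prove Proposition \ref{typeii}. The proof of Proposition \ref{typei} is obtained by taking $w_1=w$ and omitting every factor and term that involves $w_2$.

We may assume that $U$ is large. We may also assume that the $w_j$ are primitive, since otherwise the sum vanishes. Put
\[
\Psi(z):=\Phi(w_1z)\overline{\Phi(w_2z)},\qquad S:=\sum_{z\in\Omega}\Psi(z),\qquad N_j:=|w_j|^2,\qquad M:=N_1N_2\ll U^3 .
\]
Let $k$ be the largest $k_\nu$ with $h_\nu\neq0$. By linear independence, $C_{\h}:=\sum_{k_\nu=k}h_\nu C_\nu$ is a non-zero form of degree $k-1$. The form
\[
\widetilde{C}(m):=N_1^{-k}C_{\h}(w_1m)-N_2^{-k}C_{\h}(w_2m)
\]
is also non-zero. Indeed, on the unit circle the $j$-th term has maximum modulus $|w_j|^{-k-1}\max|C_{\h}|$, and $|w_1|\neq|w_2|$. Hence
\[
H(m):=RM^k\widetilde{C}(m)\prod_{\nu}G_\nu(w_1m)G_\nu(w_2m)
\]
is a non-zero form of bounded positive degree, with integer coefficients of size $U^{O(1)}$.

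\subsection{Lines with smooth determinant}
Set
\[
W:=\lfloor U^{3/4}\rfloor,\qquad V:=\lfloor U^{1/5}\rfloor,\qquad K:=30d,\qquad L:=(UW)^{1/K}.
\]
For $1\leq t\leq K$ let $\PP_t$ consist of the primes in $(2^{t-1}L,2^tL]$ which divide neither $RM$ nor the content of $H$. This excludes only $O(1)$ primes. Let
\[
\DD:=\{p_1\cdots p_K:\ p_t\in\PP_t\}.
\]
Its elements have size $\asymp UW$, and $|\DD|\gg UW(\log U)^{-K}$. We call $m=m_1+im_2$ a \emph{direction} for $z$ if $1\leq m_1\leq W$ and $[z,m]\in\DD$. If $z\in\B_U$, this implies $|m|\ll W$.

\begin{lemma}\label{directions}
The number of directions for a primitive $z=u+iv\in\B_U$ is
\[
\frac{W|\DD|}{u}\big(1+O(U^{-1/9})\big).
\]
\end{lemma}

\begin{proof}
We must count the pairs $m_1\leq W$, $D\in\DD$ with $m_1+\overline{v}D\equiv0\ (u)$. Using additive characters we get
\[
\frac{W|\DD|}{u}+O\bigg(\sum_{0<|a|\leq u/2}\frac1{|a|}\bigg|\sum_{D\in\DD}e\Big(\frac{a\overline{v}D}{u}\Big)\bigg|\bigg).
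\]
Write $D=D_1D_2$, where $D_1$ is the product of the first $K/2$ primes. The two factors vary independently and have size $\asymp Z:=(UW)^{1/2}$. Sort them into classes modulo $u':=u/(a,u)$. By Cauchy--Schwarz and orthogonality, the sum over $D$ is
\[
\ll (u')^{1/2}Z(1+Z/u')\ll UW\big(W^{-1/2}+(a,u)^{1/2}U^{-1/2}\big)\ll(a,u)\,U^{5/8}W .
\]
Since $\sum_{0<a\leq u}(a,u)/a\ll U^\epsilon$, the total error is $O(U^{5/8+\epsilon}W)$. The main term is $\gg U^{3/4-\epsilon}W$.
\end{proof}

Let $\LL$ be the set of pairs $(z,m)$ where $z\in\Omega$ and $m$ is a direction for $z$. As $\Psi$ is supported on primitive $z$, Lemma \ref{directions} gives
\begin{equation}\label{average}
S=\frac1{W|\DD|}\sum_{(z,m)\in\LL}\operatorname{Re}(z)\Psi(z)+O(U^{2-1/9}).
\end{equation}
Each pair has weight $O(U^\epsilon W^{-2})$ here, and each $z$ occurs in $O(W^2)$ pairs. In particular, any set of $O(U^{2-\eta}W^2)$ pairs is negligible.

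Define
\begin{gather*}
\Psi_p(z,m):=\Phi_p(w_1z,w_1m)\overline{\Phi_p(w_2z,w_2m)},\qquad \kappa(z):=1_{w_1z\equiv z_0\,(q)}1_{w_2z\equiv z_0\,(q)},\\
\Psi(z,m):=\kappa(z)\prod_{p\mid RM[z,m]}\Psi_p(z,m).
\end{gather*}
For $(z,m)\in\LL$ we have $|w_jm|/[w_jz,w_jm]\ll1/U$. If both $w_jz$ are regular, then Lemma \ref{local}, \eqref{size} and $|\h|\leq U^{1/2}$ show that $\Psi(z)=\Psi(z,m)+O(U^{-1/2})$. By Lemma \ref{regular} we may thus replace $\Psi(z)$ by $\Psi(z,m)$ in \eqref{average}.

For $1\leq s\leq V$, the map $(z,m)\mapsto(z+sm,m)$ preserves the determinant and moves $z$ by $O(U^{19/20})$. Only $O(U^{2-1/20})$ lattice points lie this close to the boundary of the convex set $\Omega$. Averaging over $s$, we obtain
\begin{equation}\label{lines}
S\ll U^\epsilon W^{-2}\sum_{(z,m)\in\LL}|T(z,m)|+U^{2-\eta},
\end{equation}
where
\[
T(z,m):=\E_{1\leq s\leq V}\Psi(z+sm,m).
\]

\subsection{The primes dividing the determinant}
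For $p\in\bigcup_t\PP_t$, the congruences $H(m)\equiv[z,m]\equiv0\ (p)$ have $O(p^2)$ solutions $(z,m)$ modulo $p$. Hence $O(U^2W^2/L)$ pairs in $\LL$ have $H(m)$ not coprime to $[z,m]$. We discard these, and write $\LL'$ for the set of remaining pairs.

\begin{lemma}\label{smallprimes}
If $(z,m)\in\LL'$ and $p$ divides $D=[z,m]$, then $s\mapsto\Psi_p(z+sm,m)$ is a function of the kind considered in Lemma \ref{complete}.
\end{lemma}

\begin{proof}
Since $p\nmid RMH(m)$, the numbers $\widetilde{C}(m)$ and $G_\nu(w_jm)$ are $p$-adic units. In particular $p\nmid m$, so $z\equiv cm\ (p)$ for some integer $c$. If $p\mid s+c$, then $p\mid z+sm$ and the function vanishes. As polynomials in $s$ we have, modulo $p$,
\begin{align*}
G_\nu(w_j(z+sm))&\equiv(s+c)^{g_\nu}G_\nu(w_jm),\\
A_\nu(w_j(z+sm),w_jm)&\equiv(s+c)^{g_\nu-1}G_\nu(w_jm)C_\nu(w_jm).
\end{align*}
For $p\nmid s+c$ the function therefore equals $\psi_p(\rho(s)/p^k)$, where
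\[
\rho(s)=\sum_{j}(-1)^j\sum_{\nu}\frac{p^kh_\nu A_\nu(w_j(z+sm),w_jm)}{(N_jD)^{k_\nu}G_\nu(w_j(z+sm))}.
\]
The terms with $k_\nu>k$ are zero. As $D$ is squarefree, the terms with $k_\nu<k$ vanish modulo $p$. So $\rho$ reduces to $\gamma/(s+c)$ with $\gamma\equiv-(D/p)^{-k}\widetilde{C}(m)\not\equiv0\ (p)$.
\end{proof}

\subsection{The primes dividing $RM$}
Let $\mathfrak{a}:=(w_1^*w_2^*)$, an ideal of norm $M$. If a Gaussian prime divides both $z$ and $m$, then its norm divides $[z,m]$. The elements of $\DD$ are coprime to $M$, so every $(z,m)\in\LL'$ defines a point $\tau=(z:m)$ of $\mathbb{P}^1(\Z[i]/\mathfrak{a})$. We say that two pairs in $\LL'$ are in the same \emph{class} if they have the same $\tau$ and are congruent modulo $R^d$.

\begin{lemma}\label{largeprimes}
For each class there are a function $\theta$ on $\Z$ with $|\theta|\leq1$ and a group $\Gamma$ of at most $M^{d^3}$ functions of modulus one on $\Z$, with the following property. For each $(z,m)$ in the class there is a $\chi\in\Gamma$ such that
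\[
\kappa(z+sm)\prod_{p\mid RM}\Psi_p(z+sm,m)=\theta(s)\chi(s)\qquad\text{for all } s\in\Z .
\]
\end{lemma}

\begin{proof}
Since $q\mid R$, the factor $\kappa$ depends only on the class and on $s$, and we put it into $\theta$. Now fix $j$ and write $w=w_j$, $N=N_j$ and $x_s=w(z+sm)$. Then $[x_s,wm]=ND$, where $D=[z,m]$ is coprime to $RM$. Let $p\mid RM$, and recall that $k_\nu+1\leq d$.

Suppose that $v_p(N)\leq v_p(R)$. If $p\nmid R$, then $\Phi_p(x_s,wm)=1$. If $p\mid R$, then $v_p(RN^{k_\nu})\leq v_p(R^d)$, so $\Phi_p(x_s,wm)$ is determined by $s$ and by $z,m$ modulo $R^d$. These factors also go into $\theta$.

Suppose that $v_p(N)>v_p(R)$. As $w$ is primitive, we have $\Z[i]/(w^*)=\Z/N\Z$. Choose integers $a,b$, depending only on $\tau$, such that $(a:b)$ is the reduction of $\tau$ modulo $w^*$. Then $(z,m)\equiv t(a,b)\ (w^*)$ for an integer $t$ coprime to $N$. Multiplying by $w$ we find that, as polynomials in $s$,
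\[
x_s\equiv t\,l(s)\,w\pmod N,\qquad l(s):=a+bs .
\]
Hence $\Phi_{\nu,p}(x_s,wm)$ vanishes precisely when $p\mid l(s)$ or $p$ divides both $F_\nu(w)$ and $G_\nu(w)$. These conditions depend only on the class and on $s$, and we let $\theta$ vanish when one of them holds.

Assume that they fail, and first let $p\nmid G_\nu(w)$. Then $G_\nu(x_s)=c\,l(s)^{g_\nu}+NE(s)$, where $c\in\Z_p^\times$ and $E\in\Z[s]$ has degree at most $g_\nu$. Consequently
\[
\frac1{G_\nu(x_s)}\equiv\sum_{n=0}^{d-1}\frac{(-NE(s))^n}{(c\,l(s)^{g_\nu})^{n+1}}\pmod{N^d\Z_p}.
\]
Moreover $RN^{k_\nu}$ divides $N^d$ in $\Z_p$, and $A_\nu(x_s,wm)$ has degree less than $g_\nu$ in $s$. It follows that
\[
\Phi_{\nu,p}(x_s,wm)=\psi_p\bigg(\frac{Q_{\nu,p}(s)}{N^d\,l(s)^{d^2}}\bigg)
\]
for some $Q_{\nu,p}\in\Z_p[s]$ of degree less than $d^2$. If $p\mid G_\nu(w)$, the same argument with $B_\nu$ and $F_\nu$ gives the same conclusion.

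By the Chinese remainder theorem, the product of these factors over $\nu$ and $p$ is
\[
\prod_{p:\ v_p(N)>v_p(R)}\psi_p\bigg(\frac{Q(s)}{N^d\,l(s)^{d^2}}\bigg)
\]
for some $Q\in(\Z/N^d\Z)[s]$ of degree less than $d^2$. Give this function the value $1$ wherever $\theta(s)=0$. As $Q$ varies we obtain a group of order at most $N^{d^3}$. We take for $\Gamma$ the product of the groups for $j=1,2$.
\end{proof}

To use Lemma \ref{group} we must know that the pairs in a class do not concentrate on a few determinants. Choose a constant $c_0$ such that
\[
\LL\subseteq\QQ:=\{(z,m)\in\mathbb{C}^2:\ |z|\leq c_0U,\ |m|\leq c_0W\}.
\]
For $\tau\in\mathbb{P}^1(\Z[i]/\mathfrak{a})$ let $\Lambda_\tau$ be the set of pairs in $\Z[i]^2$ which reduce modulo $\mathfrak{a}$ to a point on the line $\tau$. This is a $\Z[i]$-submodule of index $M$. Put $n_\tau:=\#(\Lambda_\tau\cap2\QQ)$.

\begin{lemma}\label{spread}
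We have $\sum_\tau n_\tau\ll U^{2+\epsilon}W^2$. For every $\tau$ and every $D\neq0$, the number of $(z,m)\in\Lambda_\tau\cap\QQ$ with $[z,m]=D$ is $O(U^{-1/8}n_\tau)$.
\end{lemma}

\begin{proof}
If $(z,m)\in\Lambda_\tau$ and $\mathfrak{d}=(z)+(m)+\mathfrak{a}$, then $\tau$ is determined modulo $\mathfrak{a}\mathfrak{d}^{-1}$. So this pair lies in $O(U^\epsilon\mathrm{N}\mathfrak{d})$ of the modules. Therefore
\[
\sum_\tau n_\tau\ll U^\epsilon\sum_{\mathfrak{d}\mid\mathfrak{a}}\mathrm{N}\mathfrak{d}\Big(\frac{U^2}{\mathrm{N}\mathfrak{d}}+1\Big)\Big(\frac{W^2}{\mathrm{N}\mathfrak{d}}+1\Big)\ll U^{2\epsilon}(U^2W^2+M),
\]
which proves the first claim.

The volume of $\QQ$ is $\asymp U^{7/2}$, while $M\ll U^3$. By Minkowski's theorem there is a $T\asymp U^{1/8}$ such that $T^{-1}\QQ$ contains a non-zero point $(z_1,m_1)$ of $\Lambda_\tau$. For each pair $(z,m)$ to be counted, the $\gg T^2$ points
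\[
(z',m')=(z+tz_1,m+tm_1),\qquad t\in\Z[i],\quad|t|\leq T,
\]
lie in $\Lambda_\tau\cap2\QQ$. Conversely, fix $(z',m')$. The expression $[z'-tz_1,m'-tm_1]$ is a polynomial of degree at most two in the real and imaginary parts of $t$. It is not identically equal to $D$, since it vanishes at $t=z'/z_1$ if $z_1\neq0$ and at $t=m'/m_1$ otherwise. So it equals $D$ for $O(T)$ Gaussian integers $|t|\leq T$. Hence the number of pairs is $O(n_\tau/T)$.
\end{proof}

\subsection{Proof of the Type I and Type II estimates}
Put
\[
J:=\lceil U^{1/(16K)}\rceil,\qquad\ell:=16K(3d^3+1),\qquad\eta_0:=\frac{2^{-2\ell K-1}}{\ell K}.
\]
Call $(z,m)\in\LL'$ \emph{large} if $|T(z,m)|>U^{-\eta_0}$. We claim that the large pairs in any one class have at most $J^K$ different determinants.

Suppose not. Then for some $t\leq K$, the prime factor of the determinant that lies in $\PP_t$ takes at least $J$ values. Choose $J$ large pairs $(z^{(n)},m^{(n)})$, $n\leq J$, in the class for which these primes $p^{(n)}$ are distinct. The sets $\PP_1,\dots,\PP_K$ are disjoint, so $p^{(n)}$ divides the determinant $D^{(n)}$ of the $n$-th pair and none of the others. Put
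\[
\phi_n(s):=\prod_{p\mid D^{(n)}}\Psi_p(z^{(n)}+sm^{(n)},m^{(n)}).
\]
By Lemma \ref{largeprimes},
\[
T(z^{(n)},m^{(n)})=\E_{1\leq s\leq V}\,\theta(s)\chi_n(s)\phi_n(s),\qquad\chi_n\in\Gamma,
\]
and $|\Gamma|J^{-\ell}\ll U^{3d^3}U^{-3d^3-1}=U^{-1}$.

Consider a product of $2\ell$ of the $\phi_n$ and their conjugates in which some index $n$ occurs exactly once. Group its factors according to the prime $p$. We get a product of at least two and at most $2\ell K$ functions, bounded by one, with pairwise coprime periods $p^k\ll L^d$. By Lemma \ref{smallprimes}, Lemma \ref{complete} applies to the factor at $p^{(n)}$ or to its conjugate. Lemma \ref{vdc} then bounds the average of the product over $1\leq s\leq V$ by
\[
\Delta\ll L^{-2^{-2\ell K}}+L^{2d}/V\ll L^{-2^{-2\ell K}},
\]
where we used $L^{2d}/V\ll U^{-1/12}$. Now Lemma \ref{group} gives
\[
U^{-\ell\eta_0}\ll L^{-2^{-2\ell K-1}}+U^{-1/2}\ll U^{-7\ell\eta_0/4}.
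\]
This is false for large $U$, and the claim is proved.

Each $\tau$ corresponds to $O(1)$ classes. By the claim and Lemma \ref{spread}, the number of large pairs is
\[
\ll J^KU^{-1/8}\sum_\tau n_\tau\ll U^{2-1/16+\epsilon}W^2 .
\]
We use $|T(z,m)|\leq1$ for these pairs and for the pairs outside $\LL'$. Then \eqref{lines} yields
\[
S\ll U^{2+\epsilon}\big(U^{-\eta_0}+U^{-1/16}+L^{-1}\big)+U^{2-\eta}.
\]
This proves Propositions \ref{typei} and \ref{typeii}. \qed

\begin{thebibliography}{99}

\bibitem{BC} S. Bettin and V. Chandee. Trilinear forms with Kloosterman fractions. \emph{Adv. Math.} 328 (2018).

\bibitem{Bourgain} J. Bourgain. A remark on solutions of the Pell equation. \emph{Int. Math. Res. Not.} (2015).

\bibitem{Burgess} D. A. Burgess. The distribution of quadratic residues and non-residues. \emph{Mathematika} 4 (1957).

\bibitem{CZ} T. Cochrane and Z. Zheng. Exponential sums with rational function entries. \emph{Acta Arith.} 95 (2000).

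\bibitem{DS} E. I. Dinaburg and Ya. G. Sinai. Statistics of the solutions of the integral equation $ax-by=\pm1$. \emph{Funct. Anal. Appl.} 24 (1990).

\bibitem{DFI1} W. Duke, J. B. Friedlander and H. Iwaniec. Equidistribution of roots of a quadratic congruence to prime moduli. \emph{Ann. of Math.} 141 (1995).

\bibitem{DFI2} W. Duke, J. B. Friedlander and H. Iwaniec. Bilinear forms with Kloosterman fractions. \emph{Invent. Math.} 128 (1997).

\bibitem{Fouvry} \'E. Fouvry. On the size of the fundamental solution of the Pell equation. \emph{J. Reine Angew. Math.} 717 (2016).

\bibitem{Gowers} W. T. Gowers. A new proof of Szemer\'edi's theorem. \emph{Geom. Funct. Anal.} 11 (2001).

\bibitem{GR} S. W. Graham and C. J. Ringrose. Lower bounds for least quadratic non-residues. In \emph{Analytic Number Theory}, Progr. Math. 85, Birkh\"auser, 1990.

\bibitem{GM} L. Grimmelt and J. Merikoski. On the greatest prime factor and uniform equidistribution of quadratic polynomials. arXiv:2505.00493.

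\bibitem{HB1} D. R. Heath-Brown. Prime numbers in short intervals and a generalized Vaughan identity. \emph{Canad. J. Math.} 34 (1982).

\bibitem{HB2} D. R. Heath-Brown. The largest prime factor of $X^3+2$. \emph{Proc. London Math. Soc.} 82 (2001).

\bibitem{Hooley} C. Hooley. On the Pellian equation and the class number of indefinite binary quadratic forms. \emph{J. Reine Angew. Math.} 353 (1984).

\bibitem{Lee} Y. Lee. Explicit bounds for large prime factors of values of irreducible polynomials. arXiv:2612.42998.

\bibitem{Merikoski} J. Merikoski. On the largest square divisor of shifted primes. \emph{Acta Arith.} 196 (2020).

\bibitem{Polymath} D. H. J. Polymath. New equidistribution estimates of Zhang type. \emph{Algebra Number Theory} 8 (2014).

\bibitem{RR} M. S. Risager and Z. Rudnick. On the statistics of the minimal solution of a linear Diophantine equation and uniform distribution of the real part of orbits in hyperbolic spaces. \emph{Contemp. Math.} 484 (2009).

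\bibitem{SS} W. Sawin and M. Shusterman. Short sums of trace functions over function fields and their applications. arXiv:2512.24080.

\bibitem{Toth} \'A. T\'oth. Roots of quadratic congruences. \emph{Int. Math. Res. Not.} (2000).

\bibitem{Xi} P. Xi. Counting fundamental solutions to the Pell equation with prescribed size. \emph{Compos. Math.} 154 (2018).

\bibitem{Zhang} Y. Zhang. Bounded gaps between primes. \emph{Ann. of Math.} 179 (2014).

\end{thebibliography}

\end{document}
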